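# Near-Optimal Tree-Decompositions of Minor-Free Graphs in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in every proper minor-closed class, a tree-decomposition whose width exceeds the treewidth by at most a constant can be computed in expected polynomial time. The known algorithms for these classes lose a constant factor. The main step is an exact algorithm: for every fixed surface, an optimal tree-decomposition of the line graph of an embedded graph can be computed in expected polynomial time. Unless NP = ZPP, a class closed under topological minors admits an additive approximation if and only if it excludes a minor.

## 1 Introduction

A tree-decomposition of a graph $G$ is *optimal* if its width equals the treewidth $\operatorname{tw}(G)$. Hendrey and Wood [15] proved that graphs in a proper minor-closed class have optimal tree-decompositions with bags of bounded treewidth; see also [14]. They asked whether the structure of such decompositions is algorithmically useful. This paper addresses the underlying question of whether optimal tree-decompositions of these graphs can be found.

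For general graphs, treewidth is NP-hard to compute [1] and to approximate within an additive constant [4]. Bonnet [5] recently ruled out every constant factor, even for cubic graphs. For planar graphs, Seymour and Thomas [23] obtain the factor $\frac32$. For $K_p$-minor-free graphs, Feige, Hajiaghayi and Lee [10] obtain the factor $O(p^2)$. Following [12], Marx, Pilipczuk and Węgrzycki [17] achieved width $10^{21}\operatorname{tw}(G)+O_p(1)$. We replace the factor $10^{21}$ by $1$.

**Theorem 1.** *For each integer $p\ge1$ there is an integer $c$ and an algorithm that, given a $K_p$-minor-free graph $G$, computes in expected polynomial time a tree-decomposition of $G$ with width at most $\operatorname{tw}(G)+c$.*

The output is always correct, since randomness is used only to break ties between shortest paths. We do not compute the treewidth exactly. For line graphs of embedded graphs, however, there is no error. Their treewidth measures the cost of contracting a tensor network [16].

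**Theorem 2.** *For each integer $g\ge0$ there is an algorithm that, given a graph of Euler genus at most $g$, computes an optimal tree-decomposition of its line graph in expected polynomial time.*

A class that is closed under topological minors and excludes no minor contains all cubic graphs. So Theorem 1 and [5] give a dichotomy.

**Corollary 3.** *Let $\mathcal G$ be a class closed under topological minors. If $\mathcal G$ excludes a minor, then treewidth can be approximated on $\mathcal G$ within an additive constant in expected polynomial time. Otherwise it is NP-hard to approximate on $\mathcal G$ within any constant factor.*

The idea behind Theorem 2 is as follows. Each possible bag is a system of curves in the surface, and gives a linear equation. Taking the bags in order of weight, only those whose equations do not follow from earlier ones matter. Uncrossing, as in [2, 15], shows that such a bag consists of a few shortest paths, except inside a region that we call a window. Larger windows are grown from smaller ones. To keep their number polynomial, we simplify windows whose boundaries touch without crossing, and show that few boundaries survive.

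Several ingredients are borrowed. Carvings into connected sets come from [23], and were used on surfaces in [17, 21]. The linear equations resemble the slopes of Robertson and Seymour [20], and greedy descent is Tamaki's commitment principle [24]. The growth of windows is modelled on Buchberger's algorithm. The counting uses tripods [9] and Cassaigne's method for counting factors of words [6], and is related to coherent routes in flow polytopes [7].

## 2 Reduction to Surfaces

This section reduces both theorems to one decision problem.

Let $D$ be a graph with non-negative integer edge-weights, written in unary. Its *line-width* is the least $K$ such that its line graph has a tree-decomposition with all bags of weight at most $K$. A *bond* is a set $X\subseteq V(D)$ such that $X$ and its complement $\bar X$ induce non-empty connected subgraphs. A *triple* is a partition of $V(D)$ into three bonds, and its *network* is the set of edges between different parts. A *carving* is a cubic tree with leaf set $V(D)$ in which the branches at each inner node form a triple. The networks of a carving are the bags of a tree-decomposition of the line graph.

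We use two consequences of Euler's formula. The first is that graphs of Euler genus $g$ have no $K_{3,2g+3}$ minor. The second is the following.

**Lemma 4.** *Partition the faces of a graph, 2-cell embedded with Euler genus $g$, into $q$ sets that are connected in the dual. The edges between different sets form a graph with minimum degree at least $2$, with $O(q+g)$ components, and with $\sum_v(\deg(v)-2)\in O(q+g)$.*

**Lemma 5.** *If $D$ is 2-connected, then for every tree-decomposition of its line graph, $D$ has a carving in which each network is contained in a bag.*

*Proof.* Use induction on $|V(D)|\ge3$, allowing parallel edges. The base case is trivial. Suppose some bond has at least two vertices on each side and has its cut inside a bag. Contracting either side preserves 2-connectivity, and the two resulting carvings combine.

Now suppose there is no such bond. For each bag $B$, the graph $D-B$ has a component $C$ containing an edge, since $D$ has some bond with at least two vertices on each side. Every component of $D-V(C)$ is a bond with its cut in $B$, and so is a single vertex. Thus $V(C)$ meets every edge. The edges of $C$ all lie in one branch at $B$; point $B$ towards that branch. Two adjacent bags point towards each other. Their components are vertex-disjoint, which is a contradiction. ∎

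Sections 3–7 prove the following.

**Proposition 6.** *For fixed $g$, one can decide in expected polynomial time whether a weighted simplicial triangulation of Euler genus at most $g$ has line-width at most $K$.*

Any graph of Euler genus at most $g$ can be embedded [18] and, after merging parallel edges, extended to such a triangulation by new vertices and edges of weight $0$. This preserves the line-width.

We can therefore construct an optimal carving of a 2-connected graph. Repeatedly contract an edge $uv$ such that $\{u\}$, $\{v\}$ and the remaining vertices form a triple of weight at most $K$, and the contracted graph has line-width at most $K$. Such an edge exists by Lemma 5. This proves Theorem 2.

For Theorem 1 we use the Graph Minor Structure Theorem of Robertson and Seymour in the following form [8], which is algorithmic [11, 13]. A *vortex* on vertices $v_1,\dots,v_r$ is a graph with a path-decomposition whose $i$-th bag contains $v_i$.

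**Theorem 7.** *For each $p$ there is a constant $c$ such that a rooted tree-decomposition of a $K_p$-minor-free graph with the following properties can be found in polynomial time.*

- *Adhesion sets have size at most $c$.*
- *After deleting a set $A$ of at most $c$ vertices, each torso is the union of a graph $G_0$ embedded with Euler genus at most $c$ and at most $c$ disjoint vortices of width at most $c$. Each vortex meets $G_0$ in $v_1,\dots,v_r$, which lie in this order around its own empty disc.*
- *Each adhesion set with a child, minus $A$, lies in a vortex bag, or is a clique of $G_0$ with at most three vertices. If it is a triangle of the latter kind, it bounds a face containing no vortex.*

*Proof of Theorem 1.* Process the nodes bottom-up. At a node $x$, add the adhesion set with the parent to $A$. Consider the components $C$ of the part of $G$ strictly below the bag of $x$. It suffices to find a tree-decomposition of that bag, with width $\operatorname{tw}(G)+O_p(1)$, in which each $N(C)$ lies in a bag and $A$ lies in every bag. For each $C$ we can then attach the child's tree-decomposition restricted to $C\cup N(C)$.

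Let $H$ consist of $G\cap G_0$ together with one *centre* adjacent to each set $N(C)\setminus A$ of size 2 or 3 that is not in a vortex bag. Then $H$ is an embedded minor of $G$. Extend $H$ to a triangulation $T$ in which $H$ is induced. Do this so that each vortex disc contains a new vertex $o$ with distinct incident triangles $\tau_1,\dots,\tau_r$ in cyclic order, where $v_i\in\tau_i$. Weight each edge of $T$ by its number of ends in $H$, and let $D$ be the dual of $T$.

In an optimal tree-decomposition of $H$, replace each bag $B$ by the set of edges of $T$ with no end in $V(H)\setminus B$. This gives a tree-decomposition of the line graph of $D$. A network $N$, viewed in $T$, has weight $\sum_{v\in V(H)}\deg_N(v)$. So by Lemmas 4 and 5, $D$ has line-width at most $2\operatorname{tw}(G)+O_p(1)$. Compute an optimal carving of $D$. Assign each $v\in V(H)$ to the subtree spanned by the triangles at $v$. This is a tree-decomposition of $H$ with width at most $\operatorname{tw}(G)+O_p(1)$.

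For each centre $z$, choose distinct triangles containing its edges. Extend the subtrees of its neighbours from these leaves to their median (any one of the leaves, if there are two), and delete $z$. A bag grows only if it is at a leaf or $\deg_N(z)\ge3$. Next add the $i$-th vortex bag to the leaf $\tau_i$, and reconnect the subtrees. An inner node gains $O_p(\deg_N(o))$ vertices. By Lemma 4, these steps and the addition of $A$ increase the width by $O_p(1)$. ∎

## 3 Essential Jumps

This section sets up the linear equations. From now on, $D$ is a triangulation with vertex set $V$, and implicit constants depend only on $g$. The faces of its cubic dual are *tiles*.

### Words and paths

A *word* is an antisymmetric integer function $z$ on the oriented edges. Its *weight* is $\|z\|=\sum_e w(e)|z(e)|$. For $\phi\in\mathbb Z^V$, put $\delta\phi(u,v)=\phi(u)-\phi(v)$ and $\|\phi\|=\|\delta\phi\|$. The *area* of $\phi$ is $a(\phi)=\sum_v\phi(v)$. Sets are identified with their indicator functions. One function is *lighter* than another if its pair $(\|\phi\|,-a(\phi))$ is lexicographically smaller.

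The cut of a set is a union of disjoint dual cycles. A *path* is a subpath of such a cycle, regarded as a word. A path $\gamma$ is *straight* if it has minimum weight in its class $\gamma+\delta\mathbb Z^V$. This can be tested by linear programming.

A class is determined by its sums around the triangles and around $O(1)$ further cycles. So paths fall into polynomially many classes. Scale the weights by a large polynomial and add small random positive integers, adjusting $K$ so that the answer is unchanged. By the Isolation Lemma [19], with probability at least $\frac12$ each class contains at most two straight paths. Subpaths of straight paths are straight, so we can list them by extension, restarting if there are too many.

A word is *plain* if it is a sum of $O(1)$ straight paths and single edges. To *guess* an object is to try polynomially many candidates. In particular, plain words can be guessed.

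### Moves and jumps

A *move* is a pair $(\phi,\phi')$. Its *pocket* is $\phi'-\phi$, and its *cost* is
$$c(\phi,\phi')=\tfrac12\big(\|\phi\|+\|\phi'\|+\|\phi'-\phi\|\big).$$
If $\phi\le\phi'$, then the *rank* of the move and of its reverse is the tuple
$$\big(c(\phi,\phi'),\,-a(\phi),\,-a(\phi'),\,\delta\phi,\,\delta\phi'\big),$$
ordered lexicographically. A *jump* is a move between bonds $Y\subset Y'$ whose pocket is a bond of weight at most $\frac23c(Y,Y')$. Its cost is the weight of the network of the corresponding triple.

A *valuation* $\sigma$ assigns a rational number to $V$ and to each bond. Every $\phi$ is a constant plus a sum of bonds whose weights add up to $\|\phi\|$. To see this, take level sets, then their components, and then the components of their complements. Fix such an expression, and use it to extend $\sigma$ to $\mathbb Z^V$.

Say $\sigma$ *satisfies* a move if $\sigma(\phi')=\sigma(\phi)+\sigma(\phi'-\phi)$. Say $\sigma$ is *$m$-valid* if it satisfies every jump of cost less than $m$, and $\sigma(X)+\sigma(\bar X)=\sigma(V)$ for every bond $X$ of weight at most $0.9m$.

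**Lemma 8.** *An $m$-valid valuation satisfies every move with cost at most $m$ and pocket of weight at most $0.9m$, unless, up to constants, the move is between nested bonds that define a triple of weight $m$.*

*Proof.* First observe a general fact about connected graphs. Suppose a function on bonds sums to the same value $\kappa$ on every complementary pair and every triple. Then it is induced by a function on the vertices with total $\kappa$. Indeed, choose the vertex function to be correct on the fundamental cuts of a spanning tree. If a bond is crossed by several tree edges, then one of its sides splits into two bonds, each crossed by fewer. The fact follows by induction.

Let $N$ be the union of the supports of $\delta\phi$ and $\delta\phi'$, and contract all edges outside $N$. If $N$ is the network of a triple of weight $m$, then we are in the exceptional case. Otherwise every remaining triple has weight less than $m$.

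Put $d(X)=\sigma(X)+\sigma(\bar X)-\sigma(V)$. In each remaining triple, $d$ vanishes on the part of least weight. The two jumps with this pocket show that $d$ agrees on the other two parts, and that $\sigma-d/2$ sums to $\sigma(V)$. So $\sigma-d/2$ is additive. Likewise, for each $r\ne0$, the indicator of $d=r$ is additive modulo 2. Each of $\phi,\phi'$ involves at most one bond with $d\ne0$, and the pocket involves none. So the contributions of $d$ cancel. ∎

A jump $J$ of cost $m$ is *essential* if some $m$-valid valuation satisfies all jumps of smaller rank but not $J$. Whenever we discuss $J$, we fix such a $\sigma$ and write $m$ for the cost. A move is *early* if it has smaller rank than $J$ and its pocket has weight at most $\frac23m$. By Lemma 8, $\sigma$ satisfies every early move. Weights exceeding $0.99m$ are *high*.

Regard the jumps as edges of a graph on the bonds, inserted in order of rank. Extend "lighter" to a total order on bonds. Say $J$ *kills* a bond $y$ of high weight if $y$ ceases to be the least bond in its component when $J$ is inserted. Consider any component, just before this insertion, whose bonds all have high weight. Its indicator, with value $0$ on $V$, is an $m$-valid valuation satisfying all jumps of smaller rank. Hence early moves cannot leave such a component, and every jump that kills a bond is essential.

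### Crooked paths

A path is *crooked* if it has weight at most $m/100$ and is not straight. A union of $O(1)$ paths with total weight $O(m)$ and no crooked subpath is plain.

We often bound weights by writing words as sums of oriented edges and ignoring cancellation. Weights and costs then refer to these bounds. A move $(\phi,\phi')$ *keeps* $\gamma$ if $\gamma$ is a summand of $\delta\phi$ and of $\delta\phi'$. It *drops* $\gamma$ if $\gamma$ is a summand of $\delta\phi$ and of $\delta(\phi-\phi')$.

**Lemma 9.** *Let $\gamma$ be a crooked path between two fixed parts of the triple of an essential jump $J$. There is a function $\Delta$ on $\mathbb Z^V$ with the following properties, where the moves in (a) and (b) are satisfied, have cost at most $m$, and have pockets of weight at most $0.8m$.*

*(a) A move that keeps $\gamma$ preserves $\Delta$.*

*(b) If a move from $\phi$ drops $\gamma$, then $\Delta(\phi)=0$.*

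*(c) If $\gamma$ is a summand of $\delta\phi$ and $\|\phi\|+\|\gamma\|\le m$, then $\Delta(\phi)=0$.*

*(d) $\Delta$ differs on the two ends of $J$, where we read $0$ at an end whose cut does not contain $\gamma$.*

*Proof.* Choose $\psi$ with $\|\gamma+\delta\psi\|<\|\gamma\|$, and put $\Delta(\phi)=\sigma(\phi+\psi)-\sigma(\phi)-\sigma(\psi)$. In cases (a), (b) and (c) respectively, the moves $(\phi+\psi,\phi'+\psi)$, $(\phi+\psi,\phi')$ and $(\phi,\phi+\psi)$ cost less than $m$. So they are satisfied by Lemma 8. In (b), the same lemma gives $\sigma(\phi'-\phi-\psi)=\sigma(\phi'-\phi)-\sigma(\psi)$. This proves (a)–(c). The same computations for the unsatisfied move $J$ give (d). ∎

## 4 Sweeps and Windows

This section describes the region swept near an essential jump $J$.

A *model* is a weighted graph $H$ with terminals $s,t$, a function $\phi_s\in\mathbb Z^V$, and a non-empty set $\phi_v\subseteq V$ for each non-terminal $v$. For each $X\subseteq V(H)\setminus\{t\}$, the *image* $\sum_{v\in X}\phi_v$ must have weight at most that of the cut of $X$ in $H$. A *state* is such a set containing $s$. We also require one of the following:

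- every state has a set as its image; or
- there are $s^*,t^*\in V$ lying in no $\phi_v$, with $\phi_s(s^*)=1$ and $\phi_s(t^*)=0$.

Weights and costs are measured in $H$, while areas and words come from the images. Early moves of $H$ are satisfied, by Lemma 8. The simplest models are obtained from $D$ by contraction.

A *sweep* is a chain of states in which one move is $J$, with cost $m$, and all other moves are early. We require that the states below $J$ are connected and the states above $J$ have connected complements.

Fix an end $y$ of a sweep, called the *near* end. The other end is *far*. Describe each state by the set $X$ in which it differs from $y$. Let $f(X)$ be the resulting change in (weight, $-$area), and let $f_1(X)$ be its first coordinate. The function $f$ is submodular, and takes distinct values on distinct nested sets. For a move from $X$ to $X'\supset X$ and any $Z$, checking each edge gives
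$$c(X\cup Z,X'\cup Z)\le c(X,X')+f_1(Z)-f_1(X\cap Z),\tag{1}$$
$$c(X\cap Z,X'\cap Z)\le c(X,X')+f_1(Z)-f_1(X'\cup Z).\tag{2}$$
If $f(Z)\le f(X\cap Z)$, then the new move in (1) is trivial, unchanged, or of smaller rank. Indeed, either its cost falls or its lower state grows. The same holds for (2) if $f(Z)\le f(X'\cup Z)$. For the pocket $P$, we also have
$$\|P\setminus Z\|\le\|P\|+f_1(Z)-f_1(Z\setminus P),\qquad \|P\cap Z\|\le\|P\|+f_1(Z)-f_1(Z\cup P).\tag{3}$$
So we may *tighten* an end of a sweep, replacing it by the lightest state between it and $J$.

A sweep $\emptyset=X_0\subset\dots\subset X_{u-1}=R\subset X_u=Z$, with last pocket $\Omega=Z\setminus R$, is *reduced* if:

- **(R1)** $f(X)>0$ for all non-empty $X\subseteq R$;
- **(R2)** $f(Z)<f(X)$ for all $X\subsetneq Z$;
- **(R3)** $f(R)<f(R\setminus N)$ whenever $\emptyset\ne N\subseteq R$ has no neighbour in $\Omega$, or has none on the far side of $Z$;
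- **(R4)** $\Omega$ is connected, and each component of $R$ has neighbours in $\Omega$, on the near side, and on the far side.

**Lemma 10.** *Suppose the near end $y$ of a sweep is tight and has high weight, and some state between the ends is lighter than $y$. Then a reduced sweep from $y$ can be computed in polynomial time. Moreover, no chain of early moves in the same direction leads from $y$ to a lighter state.*

*Proof.* Take the first $u$ such that $f$ is negative on a subset of $X_u$, and let $Z$ minimise $f$ on these subsets. Since $y$ is tight, $J$ is among the first $u$ moves. By (1)–(3), every move of the chains $(X_i\cap Z)_{i\le u}$ and $(X_i\cup Z)_{i\le u}$ is early or is $J$.

For each pocket $P$, the edges between $P\cap Z$ and $P\setminus Z$ weigh at most $m-\|y\|$. So $\sigma(P)=\sigma(P\cap Z)+\sigma(P\setminus Z)$ by Lemma 8. Summing over the moves, one of the two chains contains $J$. It is not the second, because $Z\not\subseteq X_{u-1}$. Call the first chain the *truncation*. It satisfies (R1) and (R2).

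We prove the last assertion next. Let $(X_i)$ be the truncated sweep, with pockets $P_i$. Truncate the hypothetical chain to $(N_j)$, with pockets $P'_j$ and last set $N$. By (1), (3) and (R1), the chains $(X_i\cup N)$ and $(N_j\cup Z)$ are early. By (3), the move between $P_i\setminus N_j$ and $P_i\setminus N_{j-1}$ costs at most $\|P_i\|+m-\|y\|<0.7m$. Hence
$$\sigma(P_i)=\sigma(P_i\setminus N)+\sum_j\sigma(P_i\cap P'_j),$$
and symmetrically for $P'_j$. Comparing the two routes to $Z\cup N$ shows that $J$ is satisfied, which is a contradiction. In particular, $J$ survives the modifications below.

If the last pocket is disconnected, flip its components one at a time and truncate again. Each component has neighbours on both sides, so the new moves are cheaper. Repeat until the last pocket $P$ is connected.

Now choose $\Omega$ of minimum weight with $P\subseteq\Omega\subseteq Z$. Take $\Omega$ minimal if the sweep goes upwards from $y$, and maximal otherwise. Use the states $X_i\setminus\Omega$ for $i<u$, followed by $Z$. By (2) applied to the complement of $\Omega$, no move before the last increases in rank. Neither does the last, since the weight of $\Omega$ does not increase and its set of edges to the far side does not shrink. This gives (R3).

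Finally, move into $\Omega$ each component of $R$ with no near neighbour. This increases no rank and, by (R2), does not increase $\|\Omega\|$. The rest of (R4) follows from (R1) and (R3). ∎

In a reduced sweep, the *wire* consists of the edges from the near side to $\Omega$. The *chord* consists of the edges from $\Omega$ to the far side. The *static part* consists of the edges from the near side to the far side. The wire and the static part lie in the network of $J$. By Lemma 9,
$$\text{neither contains a crooked path of weight at most } m-\|y\|.\tag{4}$$

A *window* for $J$ at $y$ is a reduced sweep in $D$ from a bond $y$ of high weight, of one of two kinds. In an *explicit* window, no vertices of $Z$ are contracted. In an *open* window, $\Omega$ is contracted and the wire contains a crooked path.

We store a window as a *patch*, that is, a surface glued from copies of tiles. The patch covers $Z$ in the explicit case and $R$ in the open case. We record its sweep, and label each boundary edge near, far or $\Omega$. For an open window we also record the chord and the weight of the wire. The static part, and the wire of an open window, are forgotten. They form the *context*. One patch may therefore serve many jumps.

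The *sides* of a patch are the maximal boundary arcs or circles with one label. By (R4), $R$ has at most $2g+2$ components. So by Lemma 4, a window has at most $c_0$ sides and chord paths, where $c_0$ depends only on $g$. The algorithm rejects candidate windows that exceed this bound or are not embedded in the surface.

## 5 Growing Windows

This section shows how to obtain a window for $J$ with a lighter near end.

A *rule* is the patch of a reduced sweep in some model, stored in the explicit or open format, with $O(1)$ sides and chord paths. It may contain several copies of one tile. Suppose $\delta\phi_0$ is the sum of the near boundary of a rule, a static part and, if the rule is open, a wire that closes up its last pocket. Applying the pockets in order gives functions $\phi_0,\dots,\phi_u$. We sign the pockets so that those given by tiles are non-negative.

Let $y$ be the near end of a window for $J$, and put $h=m-\|y\|$. An *anchor* is a set of edges of weight more than $h$. A rule *fits* $(J,y)$ from $\phi_0$ if all of the following hold.

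- One of its moves is $J$, the others are early, and $\phi_0$ equals $y$ or is lighter.
- The static part and wire consist of $O(1)$ paths of the network of $J$, with no crooked subpath of weight at most $h$.
- All pockets vanish at two vertices $s^*,t^*$ with $\phi_0(s^*)=1$ and $\phi_0(t^*)=0$.
- If the rule is open, the wire contains an anchor at whose far ends the last pocket is positive.
- One of the following holds:
  - **(F1)** all pockets vanish at the ends of an anchor in the static part;
  - **(F2)** the rule is explicit and every $\phi_i$ is a set;
  - **(F3)** the rule is open, $\phi_u$ is a set, and all earlier pockets vanish at the ends of the wire anchor.

The last move of an open rule is ranked as if it were monotone. Its pocket is positive somewhere, so this is its true rank whenever it is a jump.

A rule may run into its context, so the $\phi_i$ need not be sets. We turn them into bonds by a *chase*, described here for the upward direction. Start at a bond $Y=\phi_i$, with *cell* $C=\bar Y$. For each successive pocket, delete its recorded boundary edges one at a time. Whenever the cell splits, keep one component. The current state is the component of $\bar C$ containing $Y$.

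If only one component is adjacent to the current state, keep that one. Otherwise make the choice of least rank among those whose pocket has weight at most $\frac23m$. Such a choice exists while the state has high weight. All states and pockets of a chase are bonds.

**Lemma 11.** *Suppose a rule fits $(J,y)$. A chase away from either end of $J$ reaches a bond lighter than $y$ by early moves, except that a chase towards $\phi_0=y$ may end at $y$. If $\phi_0=y$, then a chase from $y$ reaches a lighter bond, and each of its moves is early or is $J$.*

*Proof.* Consider the chase while its state has weight at least $m-h$. We claim that the cell avoids all completed pockets given by tiles. Given this, every edge leaving the cell is counted in the cost of the current move of the rule. So the cut of the state meets every anchor, and the cell contains a far end of an edge of every anchor. Each pocket is constant on the cell once its boundary is deleted. This proves the claim inductively under (F1) or (F3). Under (F2), a cell inside a pocket would have weight at most $\frac23m$.

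Thus each move of the chase costs at most the current move of the rule. If both cost $m$, then the rule's move was one of the available choices. This gives the assertions about rank.

If the chase uses all its pockets and the last is given by tiles, then the final state is no heavier than the final function. If the last pocket is that of an open rule, then it is positive on the cell, by the wire anchor. This contradicts (F1). Under (F3), every edge leaving the cell lies on the boundary of that pocket, which is again impossible. So the chase has already reached a bond lighter than $y$. ∎

**Lemma 12.** *From a rule $E$, or a pair of rules $E,E'$, one can compute in polynomial time a list of patches and jumps with the following property. Suppose $E$ fits $(J,y)$ from $\phi_0$. If $\phi_0=y$, suppose also that $E'$ fits $(J',y)$ from $y$ in the opposite direction, where $J'$ has smaller rank than $J$. Then the list contains $J$, or a window for $J$ whose near end is lighter than $y$.*

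*Proof.* Chase away from both ends of $J$, continuing with $E'$ if $y$ is reached. On each side, stop as soon as some state between $J$ and the current state, not splitting the current pocket, is lighter than $y$. Let $\Omega^\pm$ be the last pockets. If an end of $J$ is already lighter than $y$, use the pocket of $J$ on that side. This happens on at most one side.

Let $r^\pm$ be the weights dropped by the last moves. Contract $\Omega^\pm$ and tighten the ends to $y^\pm$, named so that $y^-$ is heavier. All earlier pockets have weight at most $2h$, so
$$m-r^\pm-3h\le\|y^\pm\|\le m-r^\pm.$$
In particular, $r^-\le r^++3h$.

*The unknown edges.* Let $\xi$ be the context of $E$ minus the near boundary of $E'$. It consists of $O(1)$ paths. Put $\rho=\max\{h,\ \min\{r^+,r^-\}-h\}$. We claim that $\xi$ splits into $O(1)$ paths with no crooked subpath of weight at most $\rho$.

For $\rho=h$, this is part of the definition of fitting. Otherwise use Lemma 4 to split $\xi$ into $O(1)$ paths such that, on each side of $J$, each path avoids either the last pocket or the cut of the final chase state. Let $\gamma$ be a crooked subpath of weight at most $\rho$. On either side, let $\phi$ be the function of the rule at the start of the move during which the chase stopped.

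- If $\gamma$ avoids the final cut, then the move from $\phi$ to the final state drops $\gamma$.
- Otherwise, flipping the discarded part of the cell keeps $\gamma$, and takes $\phi$ to a function of weight at most $m-r^\pm+h$.

These moves cost at most $m$ and have pockets of weight at most $0.7m$. They are satisfied by Lemma 8, since in its exceptional case they are the last move of the chase. When that move is $J$, apply Lemma 9(c) or the convention in Lemma 9(d) directly. Thus $\Delta$ vanishes on both sides of $J$, contradicting Lemma 9. This proves the claim.

If $\|y^-\|$ is not high, then $\rho\ge m/500$. So $\xi$ is plain, and we can guess $J$. Assume now that $\|y^-\|$ is high, and apply Lemma 10 from $y^-$. We show how to reproduce the result without knowing $\xi$.

*The relevant components.* Consider the components of the set of vertices swept by the two chases and $J$, excluding $\Omega^+$. If the truncation stops before $\Omega^+$, then it lies in one component. Otherwise, the components with no far neighbour contribute nothing to $R$, and there are at most $2g+2$ others. Once we guess where the truncation stops, the minimisations in Lemma 10 separate over the components. So only $O(1)$ components are relevant, together with the chord of the last chase move.

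By Lemma 4, their boundaries consist of $O(1)$ paths. The edges of $\xi$ incident with them also form $O(1)$ paths. Each such edge is dropped by the last move on the $-$ side, or before the last move on some side. At most weight $h$ of $\xi$ is dropped before the last move on each side. So these edges weigh at most $r^-+2h\le7\rho$. Hence they form a plain word, which we guess. Guess also the stopping times, and which of the known paths separate which parts of $J$.

Each boundary path can now be traced by walking around the cell along known deleted edges and erasing closed detours. The walk goes astray only at a component of deleted edges that is attached to the boundary more than once. Since the cell is connected, Euler's formula allows only $O(1)$ such attachments, and we guess them. So the relevant components can be guessed. We recover the sweep inside them by replaying the deletions. A vertex is in the cell exactly when it can still reach the appropriate outside part.

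*The new window.* We now know the reduced sweep, except possibly its wire and last pocket. If the wire has no crooked path, guess it and make everything explicit. Otherwise keep only the last pocket contracted, and guess the weight of the wire. Tighten both ends. In the second case the near end is the heavier, by Lemma 9. If the heavier end has high weight, Lemma 10 gives the required window. Otherwise Lemma 9 shows that the context has no crooked path, and we guess $J$. ∎

## 6 Compressing Windows

This section proves the lemma that keeps the algorithm polynomial. Call a window *crooked* if its context contains a crooked path.

**Lemma 13.** *There is a polynomial $q$ and a polynomial-time procedure that turns any list of candidate windows into at most $q(|D|)$ rules, where $|D|$ is the size of the input graph, with the following property. Suppose the list contains a window for an essential jump $J$ at $y$. If this window is crooked, then some output rule fits $(J,y)$. If $J$ kills $y$, then some output rule fits $(J,y)$ from $y$.*

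The proof occupies the rest of this section. Call the windows described in the lemma *genuine*.

### Skeletons and frames

Triangulate each tile from its centre. Fix a spanning tree of the resulting graph, rooted at the centre of a tile $s^*$. Consider a patch of bounded genus, with $O(1)$ sides and no copy of $s^*$. Mark $O(1)$ tiles and boundary points, including the ends of the sides and a point on each boundary circle.

From each vertex of the patch, follow the lifted tree path until it meets the boundary. A *tripod* is a triangle together with the paths from its three corners. Join two triangles if they share an edge on none of these paths. The resulting graph is homotopy equivalent to the patch. Mark a triangle at each marked object, and repeatedly delete unmarked leaves. Only $O(1)$ remaining triangles are marked or have degree 3. Their tripods form the *skeleton*.

Each component of the complement of the skeleton is a *strip*. This is a disc that is attached to the skeleton in at most two places, and meets the boundary in at most two arcs. These arcs have no marked interior points.

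Copy each candidate window for every choice of $m$, of $s^*$ and $t^*$ outside its patch, and of at most two plain anchors outside its patch. For a genuine window, the intended choice has $s^*$ below the sweep and $t^*$ above it. It has an anchor in the static part if that weighs more than $h$, and one in the wire if the window is open. These exist by (4).

Mark boundary points so that each arc is a single edge or has weight at most $m/100$, and take a skeleton $\Pi$. Remove from the surface the skeleton, the centres of $s^*$ and $t^*$, and $O(1)$ trees of $D$ spanning the ends of the anchors. Lift each strip to its own copy of the universal cover of its component, which is a plane.

The *frame* of the window consists of these choices, the labels and attachments of the strips, their homotopy classes, and the record of which tiles at the boundary points of $\Pi$ belong to the patch. All windows with a given frame lie in a common space $\Gamma$, obtained by attaching the planes to $\Pi$. Each boundary arc cuts off an *outer half* of its plane.

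There are polynomially many frames. Indeed, cut the punctured surface into discs by $O(1)$ arcs. The homotopy class of a simple arc of polynomial length is then determined by $O(1)$ polynomially bounded normal coordinates. For the same reason, the strips of all possible windows with a given frame meet only polynomially many lifted discs. The operations below stay within these discs.

### Simplification

We enlarge windows inside $\Gamma$, keeping both ends tight. An enlarged genuine window remains a sweep in a model, although its tiles may overlap in $D$. Its *rule* is obtained by applying Lemma 10 from its heavier end.

The rule has $O(1)$ sides. To see this, attach one new face along each side of the window, cap the boundary, and use (R4), the connectivity of the states, and Lemma 4. The heavier end of a crooked genuine window stays high by Lemma 9. For an open window, it stays on the side opposite the contracted pocket. Discard any candidate that fails these conditions.

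For each rule, take a second skeleton, this time of $R$. Mark the boundary points of $\Pi$ that lie on its near boundary. If $R\ne\emptyset$, also mark a tile $x\in X_1$ incident with an edge that is newly cut by the first move. The *signature* of the rule consists of:

- the frame;
- the second skeleton in $\Gamma$, with the labels and end edges of its arcs and the status of the tiles at its boundary points;
- the direction and the weight of the near end, where the greatest cost is normalised to $m$;
- the number of tiles of $R$ flipped up to and including the *top* move, and whether that move is last.

Here the top move is the first move of cost $m$ in an upward sweep, and the last in a downward sweep. For a genuine window it is $J$. There are polynomially many signatures.

Let $E,E'$ have the same signature, and let $\alpha,\alpha'$ be corresponding near arcs. Say $\alpha'$ *kisses* $\alpha$ if they share a subpath at both ends of which $\alpha'$ turns into the region $R$ of $E$. Suppose this happens. Let $W'$ be the window of $E'$, and let $O$ be the union of its near outer halves. At each end of the common subpath there is a component of $R\cap O$. These components avoid both skeletons.

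**Case 1: one of these components, $P$, meets the boundary of $R$ only in near edges.** Every other edge leaving $P$ lies on the near boundary of $W'$. Attach $P$ to $W'$, and extend the sweep outwards through the sets $X_i\cap P$ of $E$ in reverse order. Whenever a bounded part of the outer half is cut off, flip it at once. By (R1) and submodularity, the new end is lighter and tight. The strip remains a disc, and its arc does not gain weight.

The new moves are early. By (2) and (R1), they cost at most $m$. If the rules go upwards, then $f_1\ge1$ on non-empty subsets of $R$, so the new moves cost less than $m$. If the rules go downwards, then the new moves lie above $J$, and so have larger area. Their pockets weigh at most $m/25$.

**Case 2: both components reach the other arc $\beta$ of the strip, and $\beta$ is not near.** Then $\alpha'$ continues from both ends of the common subpath to $\beta$. Otherwise it would cut off one of the two components from $\beta$. So a subpath of $\alpha'$ and a subpath of $\beta$ bound a disc $N\subseteq R$ with $x\notin N$. Discard $W'$.

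To justify this, suppose $W'$ is genuine and crooked. Flip $N$ from the near end of $W'$, in the order given by $E$. By (R3), the result is lighter, and $\|N\|\le m/50$. By (1) with $Z=R\setminus N$, the moves cost at most $m$.

If the rules go upwards, the costs are less than $m$. Indeed, $x\in X_i\setminus N$ for $i\ge1$, and the first move omits the newly cut edge at $x$. If the rules go downwards, a move of cost $m$ has flipped fewer tiles than the top move of $E$. By the signature, it has smaller rank than $J$. So all these moves are early.

Omit the tiles in $O$. This increases no cost, and strictly decreases the cost once a tile has been omitted. Truncate the chain to $(N_j)$, with last set $N'$. Only its last pocket can weigh more than $\frac23m$. Let $\gamma$ be a crooked path in the original context of $W'$, chosen in the wire if $W'$ is open.

Suppose first that the last pocket weighs at most $\frac23m$. If $W'$ is explicit, this contradicts Lemma 10. If $W'$ is open, continue with its sweep united with $N'$, subtracting from the last pocket the tiles of $N'$ that lie on its side. By (1) and (3) these moves are early, and the last drops $\gamma$. So $\Delta$ vanishes on both sides of $J$, contradicting Lemma 9.

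Now suppose the last pocket weighs more than $\frac23m$. Then tiles were omitted, so the last move $(\phi,\phi')$ costs less than $m$. Also $\|\phi'\|<m/2$. The move $(\phi,\phi-\phi')$ has the same cost, is satisfied, and drops $\gamma$. So $\Delta$ vanishes on the near side. It vanishes on the far side too. If $W'$ is open, this follows from its own last move. If $W'$ is explicit, apply the same argument to $(N_j\cup Z)$, where $Z$ is the last set of $E'$. This again contradicts Lemma 9.

Finally, suppose $J$ kills $y$. In either case we found early moves from $y$ to a lighter function. This is impossible, since early moves cannot leave the component of $y$. So such a window is neither changed nor discarded.

Each operation enlarges or discards a window. So after polynomially many operations there are no kisses.

### Counting

Fix a signature and one near arc. Regard its surviving versions as strings of edges of $\Gamma$, with direction and co-orientation, over an alphabet of polynomial size. They have common first and last letters. Pad them with infinitely many copies of one new letter on the left, and of another on the right.

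Each non-empty factor has at most two left extensions and at most two right extensions. If it has two of each, then not all four combinations occur, since turning inwards twice and outwards twice would be a kiss. Thus its number of two-sided extensions is less than the sum of its numbers of one-sided extensions.

If $p_\ell$ is the number of factors of length $\ell$, then summing gives $p_{\ell+2}\le2p_{\ell+1}-p_\ell$. Hence $p_\ell\le\ell p_2$. The strings have polynomial length, so there are polynomially many of them. Therefore the regions $R$ have polynomially many near boundaries, with a bound independent of the input list.

### Selection

Store a rule as explicit if its last pocket is known and its wire has no crooked path. The wire is then plain. Store all other rules as open. Group the rules by signature and by near boundary in $\Gamma$, including the wire for explicit rules. There are polynomially many groups.

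Consider the conditions in the definition of fitting other than those on rank and context, together with the weight bound on the last pocket. They can be tested from the following data:

- the plain anchors, or the whole static part if it weighs at most $h$;
- for an open rule, the weight and class of the wire, and its sums along $O(1)$ fixed walks joining $s^*$, $t^*$ and the anchors.

Indeed, the wire vanishes on the walks along either side of an anchor path. So these data determine the last pocket at all relevant vertices.

The rule of a genuine window passes the test for its own data. If the original static part weighs more than $h$, then (F1) holds by the choice of frame. Otherwise the window is unchanged or open. An open window keeps its far end: that end is lightest among the states beyond $J$, and by submodularity each new near end is lightest among the states before the last move. So (F2) or (F3) holds. The wire anchor and the condition on the context come from (4).

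For each group and each test, output a passing rule whose top move has least rank. Ranks can be compared without the context, since differences of words do not involve it, and they determine differences of areas.

It remains to show that the output rule $E'$ cannot have a top move of smaller rank than that of a genuine rule $E$. Otherwise all its moves would be early. If the rules are explicit, their union in $\Gamma$ is a model, contradicting Lemma 10. If they are open, then the last move of each drops a crooked path of the wire, contradicting Lemma 9. So the top move of $E'$ is $J$, and $E'$ fits. This proves Lemma 13. ∎

## 7 The Algorithm

This section proves Proposition 6. We may assume that every vertex has weighted degree at most $K$.

### Finding the essential jumps

If $J$ has lower end $Y$, define the *height* of $(J,y)$ to be $(m-\|y\|,\ a(y)-a(Y))$, ordered lexicographically. Height increases when $y$ gets lighter. It does not increase when $J$ is replaced by a jump of smaller rank. There are polynomially many heights.

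We maintain a set of rules and a list of jumps. Initially, list all jumps whose networks are plain. By Lemma 9, these include every essential jump with no end of high weight. Every other essential jump has a plain chord when viewed from its heavier end, again by Lemma 9. Its wire is plain or contains a crooked path. So we can guess an *initial window* for it, using Lemma 10.

Run one round for each height, in increasing order. Each round has three steps.

1. Form a pool consisting of the initial windows and the patches given by Lemma 12 for all current rules and pairs of rules. List the jumps given by that lemma. Also list every jump obtained by giving a patch in the pool a plain context.
2. For each listed jump, start with the sweep consisting of that jump. Repeatedly tighten the ends and extend the heavier end outwards, as long as a chase with a current rule reaches a lighter bond by early moves. If the final heavier end has high weight, add the explicit window given by Lemma 10 to the pool.
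3. Apply Lemma 13 to the pool, and add its output to the set of rules.

Each round adds at most $q(|D|)$ rules, so the total time is polynomial.

**Lemma 14.** *Let $J$ be essential with cost at most $K$. If $J$ kills $y$, then by the round for the height of $(J,y)$, some stored rule fits $(J,y)$ from $y$. If $J$ kills no bond, then $J$ is listed.*

*Proof.* Use induction on the rank of $J$. Consider the components just before $J$ is inserted, and a window for $J$ at $z$. Early moves cannot leave a component of high weight. So if $z$ is least in its component, then $J$ joins that component to one containing a lighter bond, and $J$ kills $z$. For the same reason, if $J$ kills $y$, then every sweep through $J$ has an end that is no lighter than $y$.

Suppose the window is in the pool by the round for $(J,z)$, as is the case for the initial window. If $J$ kills $z$, then Lemma 13 applies. Otherwise a jump $J'$ of smaller rank kills $z$. By induction, some rule fits $(J',z)$ from $z$ by the end of this round. By Lemmas 10 and 11, its direction is opposite to that of the window.

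If the window is crooked, Lemmas 13 and 12 show that the next round lists $J$ or has a window for $J$ of greater height. If the window is not crooked, then $J$ is already listed.

Finally, suppose $J$ is listed and kills $y$. In the round for $(J,y)$, the rules needed to extend all ends of smaller height are available. So step 2 produces a window at $y$, and Lemma 13 applies. ∎

### A linear system

Fix a word of minimum weight in the class of each path. Let $\mathcal F$ be the set of functions of weight at most $K$, up to constants, whose words are sums of $O(1)$ of these words and single edges. This set has polynomial size.

Every bond $X$ has a *reduction* to a sum of members of $\mathcal F$. Cut $\delta X$ into $O(1)$ pieces, each a single edge or a path of weight at most $\|X\|/100$. Along each path, replace successively longer prefixes by their fixed minimum words. Each step is a move of cost at most $1.03\|X\|$. Its pocket is in $\mathcal F$ and weighs at most $\|X\|/50$. The final function is also in $\mathcal F$.

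For a bond $y$, try a chase with every stored rule, in both directions, for every $m\le K$. Consider those that reach a lighter bond and have greatest cost $m$. If there is one, choose one whose greatest rank is least, and let $y'$ be its end.

Form the following linear system in the values of a valuation with $\sigma(V)=1$.

- (i) $\sigma(\{v\})=0$ and $\sigma(V\setminus\{v\})=1$ for each $v\in V$.
- (ii) $\sigma(\chi)+\sigma(-\chi)=0$ for each $\chi\in\mathcal F$.
- (iii) The equation of each listed jump of cost at most $K$.
- (iv) For each $y\in\mathcal B$ for which $y'$ exists, the sum of the equations along the chase from $y$ to $y'$, with each pocket replaced by its reduction.

Here $\mathcal B$ is the set of bonds occurring in (i)–(iii), closed under $y\mapsto y'$. The system has polynomial size. The next lemma completes the proof of Proposition 6, and thus of Theorems 1 and 2.

**Lemma 15.** *The system is solvable if and only if $D$ has line-width greater than $K$.*

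*Proof.* Suppose the line-width exceeds $K$. Replace each edge $e$ by $w(e)$ parallel edges. By [22], the line graph has a bramble of order greater than $K$. So for every edge set $N$ of weight at most $K$, exactly one component of $D-N$ contains a member of the bramble. Let $\sigma(X)=1$ if $X$ contains this component for the cut of $X$, and let $\sigma(X)=0$ otherwise. This valuation satisfies every move of cost at most $K$, and solves the system.

Conversely, extend a solution arbitrarily to all bonds. We process the jumps of cost at most $K$ in order of rank, making each one satisfied without changing $\sigma$ on $\mathcal B$.

When we reach $J$, the valuation is $m$-valid. Otherwise take a bond $X$ of least weight with $\sigma(X)+\sigma(\bar X)\ne1$, so $\|X\|\le0.9m$. Then $\sigma$ is $1.05\|X\|$-valid. Applying Lemma 8 to the reduction of $X$ and to its negative contradicts (ii).

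Suppose $J$ is not satisfied. Then $J$ is essential, and by (iii) it is not listed. By Lemma 14, it kills some bond $y$. Let $\mathcal C$ be the component of $y$ just before $J$ is inserted.

We claim that $\mathcal C$ is disjoint from $\mathcal B$. Every $x\in\mathcal C\setminus\{y\}$ is killed by a jump of smaller rank. So by Lemmas 14 and 11, the chosen chase from $x$ is early, and $x'\in\mathcal C$. Hence if $\mathcal C$ meets $\mathcal B$, then $y\in\mathcal B$. By the same lemmas, each move of the chosen chase from $y$ is early or is $J$. It leaves $\mathcal C$, so it uses $J$. But then (iv) and Lemma 8 imply that $J$ is satisfied. This proves the claim.

Add a constant to $\sigma$ on $\mathcal C$ so that $J$ is satisfied. Each earlier jump has both or neither of its ends in $\mathcal C$, and its pocket has too little weight to lie in $\mathcal C$. So the earlier jumps remain satisfied.

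At the end, put $\sigma'(X)=\frac12(\sigma(X)+1-\sigma(\bar X))$. As in Lemma 8, $\sigma'$ sums to $1$ on every triple of weight at most $K$. It also sums to $1$ on complementary pairs, and vanishes on single vertices. If $D$ had a carving of width at most $K$, then induction from the leaves would show that $\sigma'$ vanishes on both sides of each tree edge. This is impossible. By Lemma 5, the line-width exceeds $K$. ∎

## 8 Open Problems

1. Can treewidth be computed exactly in polynomial time in every proper minor-closed class? The additive error in Theorem 1 arises only in Section 2.

2. Can the algorithm in Theorem 1 be made deterministic, or made to run in time $f(p)\,|V(G)|^{O(1)}$?

3. For graphs of Euler genus $g$, the output of Theorem 1 can be refined in polynomial time by passing to a minimal triangulation. By [15], its bags then have treewidth at most $\max\{4g+2,3\}$. Can bags of bounded treewidth be obtained efficiently in every proper minor-closed class, at the same width?
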